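\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{facts}[theorem]{Facts}
\numberwithin{equation}{section}

\title[Lipschitz bounds for real algebraic maps]{Lipschitz Bounds for Real Algebraic Maps\\ via Chen Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a regular map of degree $D$ from a compact real algebraic manifold to a simply connected one is homotopic to a map with Lipschitz constant $D\exp(C\sqrt{\log D})$. For open semi-algebraic targets the bound is optimal up to the subpolynomial factor. Hence the number of homotopy classes of maps of degree $D$ grows polynomially, and for the homotopy groups of open targets we find the exact exponent. The proof recovers the least Lipschitz constant in a homotopy class from Chen's connection, up to the same factor and with no formality assumption. In particular, Gromov's distortion conjecture, which is false as stated, holds at the level of exponents.
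\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Using Sullivan's minimal models, M.~Gromov shows in \cite{Gr78} that only polynomially many elements of a homotopy group of a compact simply connected manifold have an $L$-Lipschitz representative. Real algebraic geometry has an older measure of the complexity of a map, namely its degree. The inequalities of Petrovsky--Oleinik, Arnold and Khovanskii \cite{PO,Ar,Kh} bound the Brouwer degree of a polynomial map to $\R^N\setminus 0$ by its algebraic degree.

We consider the corresponding problem for arbitrary homotopy classes: which of them can be represented in degree $D$? Let $X$ be a compact nonsingular real algebraic set. Let $Y$ be a simply connected nonsingular real algebraic set or open semi-algebraic set. For $\alpha\in[X,Y]$, let $\deg\alpha$ be the least degree of a regular map in $\alpha$, and let $\Lip\alpha$ be the least Lipschitz constant, measured in a compact model of $Y$. Our main result is the inequality
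\begin{equation}\label{eq:main}
\Lip\alpha\ \le\ \deg\alpha\cdot\exp\bigl(C\sqrt{\log\deg\alpha}\,\bigr).
\end{equation}
When $Y$ is open, Jackson's approximation theorem gives $\deg\alpha\le C\Lip\alpha$. So the two notions of complexity agree up to a subpolynomial factor.

For polynomial maps with values in a fixed compact subset of $Y$, a linear bound follows from the Bernstein--Markov inequality \cite{BLMT}. There is no pointwise estimate once the map has a denominator or approaches the boundary of $Y$. Already the M\"obius transformations of a sphere have bounded degree and unbounded derivative. Counting components of the space of coefficients bounds the number of classes only by the exponential of a power of $D$. Approximation theorems, such as that of Lerario and Stecconi \cite{LS}, go in the direction opposite to \eqref{eq:main}.

We pass from degrees to Lipschitz constants through a third quantity. Chen's connection on $Y$ is a differential form with values in a free graded Lie algebra. We say that such a form has \emph{size} at most $L$ if its component of form degree $q$ and bracket length $\ell$ is bounded by $L^{q+\ell-1}$. Manin's shadowing principle \cite{Ma} produces $O(L)$-Lipschitz maps from the much stronger bound $L^q$. Berdnikov and Manin close gaps of this kind for the \emph{scalable} targets of \cite{BM}. For formal targets, Berdnikov, Guth and Manin \cite{BGM} construct self-maps and null-homotopies that are optimal up to subpolynomial factors. Both works use scaling self-maps, which a general target does not have.

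The paper is arranged as follows. Section~\ref{sec:prelim} fixes notation and gives normal forms for connections on simplices and spheres. The results that we quote from quantitative homotopy theory are stated in Appendix~\ref{sec:app}.

Section~\ref{sec:dil} closes the gap for all simply connected targets.

\smallskip
\noindent{\bf Corollary \ref{cor:lip}.} {\it If the connection induced by a map is gauge equivalent to one of size at most $L$, then the map is homotopic to an $L\exp(C\sqrt{\log L})$-Lipschitz map.}
\smallskip

\noindent We allow an extra factor $B$ for each letter of a bracket. After rescaling, the whole differential of the Lie algebra, including its quadratic part, is $O(1/B)$. Over a range of scales $B^c$ the target then behaves like a wedge of spheres, which is scalable, and crossing this range costs only a constant factor. Balancing $B$ against the number of ranges, as in the bound for null-homotopies in \cite{Ma}, gives the stated loss.

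In Section~\ref{sec:fibre} we show that a regular map of degree $D$ induces a connection of size $O(D)$, up to gauge equivalence. In a suitable gauge, the connection is controlled by integrals over correspondences built from several copies of the graph of the map. B\'ezout's theorem bounds these integrals, whatever the coefficients of the map are. Section~\ref{sec:main} combines the two results and proves \eqref{eq:main}.

Section~\ref{sec:ex} treats homotopy groups. Bracket length filters $\pi_k(Y)\otimes\R$. If $\alpha$ has infinite order and depth $\ell$ in this filtration, and $Y$ is open, then
\[
\deg(N\alpha)=N^{\frac1{k+\ell-1}+o(1)}\qquad(N\to\infty).
\]
The same formula holds for $\Lip(N\alpha)$, for every $Y$. Gromov conjectured that the lower bounds for Lipschitz constants given by differential forms are sharp \cite{Gr99}; see \cite[\S1]{Ma}, and see \cite{El} for such bounds in terms of iterated integrals. They are not always sharp up to a constant \cite[Thm.~C]{BM}. Our formula shows that Chen's connection always gives the correct exponent.

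\section{Preliminaries}\label{sec:prelim}

We first define the two measures of complexity, and then the connections that relate them.

\subsection{Regular maps and Lipschitz constants}

A \emph{Nash} manifold or map is one that is both smooth and semi-algebraic. Throughout, $X\subset\R^M$ is a compact Nash submanifold without boundary, and $Y\subset\R^N$ is a simply connected Nash submanifold. This covers the cases in the introduction.

The manifold $Y$ is semi-algebraically homotopy equivalent to a compact polyhedron in some Euclidean space \cite[Ch.~9]{BCR}. Let $Z$ be a compact smooth regular neighbourhood of this polyhedron. By Efroymson's theorem \cite[Thm.~8.8.4]{BCR}, a continuous semi-algebraic function on $Y$ is a uniform limit of Nash functions. We may therefore fix a Nash homotopy equivalence $\rho\colon Y\to Z$. We also fix a smooth homotopy inverse $\iota\colon Z\to Y$.

\begin{definition}
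A \emph{regular map of degree at most $D$} is a map $f\colon X\to Y$ of the form $(P_1/Q,\dots,P_N/Q)$, where $P_i$ and $Q$ are real polynomials of degree at most $D$ and $Q$ has no zero on $X$. For $\alpha\in[X,Y]$:
\begin{enumerate}[a.]
\item $\deg\alpha$ is the least $D\ge2$ for which $\alpha$ contains such a map, or $\infty$ if there is none;
\item $\Lip\alpha$ is the infimum of the $L\ge2$ for which $\rho_*\alpha$ contains an $L$-Lipschitz map $X\to Z$.
\end{enumerate}
\end{definition}

If $Y$ is compact, then $\rho$ and $\iota$ are Lipschitz, so using $Y$ in place of $Z$ changes $\Lip\alpha$ by a bounded factor. The letter $C$ denotes constants which may change from line to line and never depend on $D$, $L$ or $\alpha$.

\subsection{Forms and connections}

A \emph{complex} is a finite simplicial complex whose simplices are regular with unit edges. We identify compact manifolds with complexes by bi-Lipschitz triangulations. An integer $n\ge2$ bounds the dimension of the complexes under consideration.

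Let $\g$ be the free graded Lie algebra on $V=\bigoplus_{j\ge1}V_j$, where $V_j=H_{j+1}(Z;\R)$. It has finite dimension in each degree. A \emph{differential} on $\g$ is a derivation $\delta$ of degree $-1$ which satisfies $\delta^2=0$ and strictly raises bracket length. We allow $\delta=0$.

\subsubsection{Notation}\mbox{}

\begin{center}
\begin{tabular}{l p{9.8cm}}
\hline
$\Omega^*(K)$, $\|\cdot\|$ & Whitney's flat forms on $K$ and their supremum norm; see Facts~\ref{facts}.\\
$\g_{j,\ell}$ & The part of $\g$ of degree $j$ and bracket length $\ell\le j$, with a fixed norm. Its \emph{weight} is $j+\ell$.\\
$S_{B,\Lambda}$ & The Lie algebra endomorphism that multiplies $\g_{j,\ell}$ by $B^\ell\Lambda^{j+\ell}$.\\
$|\delta|$ & The largest norm of a block $\g_{j,\ell}\to\g_{j-1,\ell'}$ of $\delta$ with $j\le n$.\\
$\omega_{j,\ell}$, $\omega_\ell$, $\omega^+$ & The components of $\omega\in\Omega^*(K)\otimes\g$ in $\g_{j,\ell}$, in length $\ell$, and in lengths $\ge2$.\\
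$\vol$ & A fixed top-degree form of integral $1$ on a sphere.\\
\hline
\end{tabular}
\end{center}
\smallskip

Weights add under brackets, and a differential never lowers weight. We grade $\Omega^*(K)\otimes\g$ by form degree minus Lie degree, and use the Koszul sign rule.

\begin{definition}
A \emph{$\delta$-connection} on $K$ is an element $\omega\in\bigoplus_j\Omega^{j+1}(K)\otimes\g_j$ such that
\begin{equation}\label{eq:MC}
d\omega+\delta\omega+\tfrac12[\omega,\omega]=0 .
\end{equation}
It is \emph{horizontal} if $\omega^+=0$. For $L\ge1$, it has
\begin{enumerate}[a.]
\item \emph{size} at most $L$ if $\|\omega_{j,\ell}\|\le L^{j+\ell}$ for all $j,\ell$;
\item \emph{dilatation} at most $L$ if $\|\omega_{j,\ell}\|\le L^{j+1}$ for all $j,\ell$.
\end{enumerate}
\end{definition}

The Lie algebra $\bigoplus_j\Omega^j(K)\otimes\g_j$ is nilpotent. Its group $G(K)$ is the \emph{gauge group}, and we put $\|e^v\|=\max(\|v\|,\|dv\|)$. This group does not depend on $\delta$. It acts on $\delta$-connections by
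\begin{equation}\label{eq:gauge}
e^v*_\delta\omega=e^{\ad v}\omega-\sum_{i\ge0}\frac{(\ad v)^i}{(i+1)!}\,(dv+\delta v).
\end{equation}

\begin{remark}\label{rem:gauge}
The following properties are immediate from the formulas.
\begin{enumerate}[i.]
\item The group law and the action are polynomial, of degree bounded in terms of $n$. So bounded inputs give bounded outputs, and $\|g*_\delta0-g*_00\|\le C|\delta|$ when $\|g\|$ is bounded.
\item If $v$ has pure length $\ell$, then $e^v*_\delta\omega$ agrees with $\omega$ in lengths $<\ell$, and its component of length $\ell$ is $\omega_\ell-dv$.
\item One has $e^v*_00=0$ if and only if $dv=0$.
\item For $S=S_{B,\Lambda}$ with $B,\Lambda>0$, the map $S^{-1}$ takes $\delta$-connections to $S^{-1}\delta S$-connections and respects gauge equivalence.
\end{enumerate}
\end{remark}

\subsubsection{Normal forms}
For a simplex $\sigma$, let $\sigma'$ be its image under the homothety of ratio $\frac12$ about the barycentre.

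\begin{lemma}\label{lem:simplex}
Let $\omega$ be a $\delta$-connection on a simplex $\sigma$, with $\|\omega\|\le A$ and $|\delta|\le1$. Then $\omega=h*_\delta0$ for some $h$ with $\|h\|\le C(A,n,V)$. If $\omega$ vanishes on $\sigma'$, one may take $h=1$ on $\sigma'$.
\end{lemma}

\begin{proof}
By \eqref{eq:MC}, the shortest nonzero component $\omega_\ell$ is closed. Let $v$ be the primitive given by the cone operator at the barycentre. Then $\|v\|\le C\|\omega_\ell\|$, and $v$ vanishes on $\sigma'$ if $\omega$ does. Acting by $e^v$ removes $\omega_\ell$. After at most $n$ steps the connection is zero.
\end{proof}

\begin{lemma}\label{lem:sphere}
Fix $\delta$ and $k\ge2$. A $\delta$-connection of size at most $L$ on $S^k$ is gauge equivalent to $\vol\otimes z$, where $z\in\g_{k-1}$ is a cycle with $|z_\ell|\le CL^{k-1+\ell}$ for all $\ell$. Homologous cycles give gauge equivalent connections.
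\end{lemma}

\begin{proof}
Suppose that the components of length $<\ell$ lie in $\vol\otimes\g_{k-1}$. Their brackets vanish, so \eqref{eq:MC} gives $d\omega_\ell\in\vol\otimes\g$. By Stokes' theorem, $d\omega_\ell=0$. Hence $\omega_\ell=\vol\otimes z_\ell+dv$, where each component of $z_\ell$ and $v$ is bounded by a constant times the corresponding component of $\omega_\ell$. Act by $e^v$. The size remains $O(L)$, because weights add under brackets and $\delta$ does not lower them. We end with $\vol\otimes z$, and $\delta z=0$ by \eqref{eq:MC}. Finally, for $y\in\g_k$ the element $e^{\vol\otimes y}$ changes $z$ by $\pm\delta y$.
\end{proof}

\subsubsection{Models}
A $\delta$-connection on $K$ is the same as a morphism of differential graded algebras from the Chevalley--Eilenberg algebra $C^*(\g,\delta)$ to $\Omega^*(K)$. The next statement collects results of Quillen, Sullivan and Chen; see \cite{Ch} and \cite[\S\S15, 24]{FHT}.

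\begin{theorem}\label{thm:model}
A compact simply connected manifold $Z$, possibly with boundary, has a \emph{model}: a differential $\delta$ on $\g$ and a smooth $\delta$-connection $\omega_Z$ for which $C^*(\g,\delta)\to\Omega^*(Z)$ is a quasi-isomorphism. For every model and $k\ge2$ there is an isomorphism
\[
\pi_k(Z)\otimes\R\cong H_{k-1}(\g,\delta)
\]
which takes $[f]$ to $[z]$ whenever $f^*\omega_Z$ is gauge equivalent to $\vol\otimes z$. The real Hurewicz image of $[f]$ vanishes exactly when $z_1=0$.
\end{theorem}

We fix a model $(\delta_Z,\omega_Z)$ of $Z$. A second manifold with the same Lie algebra will also be needed.

\begin{example}\label{ex:W}
Let $x_i\in V_{q_i-1}$ run through a homogeneous basis of $V$. Let $W$ be the boundary connected sum of the manifolds $S^{q_i}\times D^{p-q_i}$, for a large $p$. It is homotopy equivalent to $\bigvee S^{q_i}$. Let $\mu_i$ be the pull-back of a form of integral $1$ on $S^{q_i}$, chosen so that $\mu_i$ vanishes near the connecting regions, and extended by zero. All products $\mu_i\wedge\mu_{i'}$ vanish, so $\mu=\sum\mu_i\otimes x_i$ is a horizontal $0$-connection. Since $\g$ is free, the reduced cohomology of $C^*(\g,0)$ is dual to $V$. Hence $(0,\mu)$ is a model of $W$.
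\end{example}

\section{Size and dilatation}\label{sec:dil}

The subject of this section is the following theorem. We state it together with its two ingredients, and give the proofs afterwards.

\begin{theorem}\label{thm:dil}
Fix a complex $K$ and a differential $\delta$. There is a constant $C$ such that, for $L\ge2$, every $\delta$-connection on $K$ of size at most $L$ is gauge equivalent to one of dilatation at most $L\exp(C\sqrt{\log L})$.
\end{theorem}

Combining this with the shadowing principle (Corollary~\ref{cor:shadow}) gives a statement about maps.

\begin{corollary}\label{cor:lip}
Let $f\colon K\to Z$ be a Lipschitz map and $L\ge2$. If $f^*\omega_Z$ is gauge equivalent to a connection of size at most $L$, then $f$ is homotopic to an $L\exp(C\sqrt{\log L})$-Lipschitz map. The constant depends only on $K$, $Z$ and the model.
\end{corollary}

The first ingredient is an extension property for the zero differential.

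\begin{proposition}\label{prop:ext}
Let $\sigma$ be a $k$-simplex with $2\le k\le n$, and let $0<\ve\le1$. Suppose that $u\in G(\partial\sigma)$ satisfies
\[
\|u\|\le A,\qquad\|(u*_00)^+\|\le A\ve .
\]
Then $u$ extends to an element $\tilde u\in G(\sigma)$ with
\[
\|\tilde u\|\le C,\qquad\|(\tilde u*_00)^+\|\le C\ve^{1/n},
\]
where $C=C(A,n,V)$.
\end{proposition}

The second says that, for a small differential, every bounded connection is equivalent to a nearly horizontal one. Its constant does not depend on the complex.

\begin{proposition}\label{prop:step}
Put $c=n^{-n}$. There is a constant $C_1=C_1(n,V)\ge1$ with the following property. Let $K$ be any complex of dimension at most $n$, let $0<t\le1$, and let $\delta$ be a differential with $|\delta|\le t$. Then every $\delta$-connection $\psi$ on $K$ with $\|\psi\|\le1$ is gauge equivalent to a connection $\psi'$ with
\[
\|\psi'\|\le C_1,\qquad\|(\psi')^+\|\le C_1t^c .
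\]
\end{proposition}

Here and below, the norm of a $\g$-valued form is the largest norm of its components. Later sections use only Corollary~\ref{cor:lip}.

\subsection{The zero differential}

We begin by realizing prescribed periods with horizontal connections.

\begin{lemma}\label{lem:bubble}
Let $\sigma$ be a $k$-simplex with $2\le k\le n$, and let $z\in\g_{k-1}$ satisfy $|z|\le A$. There is $b\in G(\sigma)$ with $\|b\|\le C(A,n,V)$ such that:
\begin{enumerate}[i.]
\item $b*_00$ is horizontal and vanishes outside $\sigma'$;
\item $\log b|_{\partial\sigma}$ lies in $\Omega^{k-1}(\partial\sigma)\otimes\g_{k-1}$ and has integral $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a $k$-dimensional complex, forms of degree $2k-1$ vanish. Therefore
\begin{equation}\label{eq:top}
e^v*_0\xi=\xi-dv\qquad\text{for } v\in\Omega^{k-1}\otimes\g_{k-1},\ \ \xi\in\Omega^k\otimes\g_{k-1}.
\end{equation}
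In particular, on $S^k$ the gauge class of such a $\xi$ depends only on its integral.

Call $y\in\g_{k-1}$ \emph{realizable} if $\vol\otimes y$ is gauge equivalent to a horizontal $0$-connection on $S^k$. Pulling back by a reflection and by the pinch map $S^k\to S^k\vee S^k$ shows that the realizable elements form a subgroup. This subgroup spans $\g_{k-1}$ by Theorem~\ref{thm:model} for $W$, since every pull-back of $\mu$ is horizontal. It is also stable under the maps $S_{\lambda,1}\colon y\mapsto\sum\lambda^\ell y_\ell$. By the Vandermonde determinant for $\lambda=1,\dots,k-1$, it contains a nonzero multiple of each component $y_\ell$ of each of its elements.

Thus $\g_{k-1}$ has a basis $y^1,\dots,y^p$ of realizable elements of pure lengths $\ell_1,\dots,\ell_p$. Fix $g_i\in G(S^k)$ with $g_i*_0(\vol\otimes y^i)$ horizontal. Write $-z=\sum a_iy^i$ and put $\lambda_i=|a_i|^{1/\ell_i}$. The element $S_{\lambda_i,1}g_i$ is bounded and makes $\vol\otimes|a_i|y^i$ horizontal.

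Place these data on the $i$-th sphere of a wedge of $p$ spheres. Pull them back by a Lipschitz map from $\sigma$ to the wedge which is constant outside $\sigma'$ and has degree $\pm1$ over the $i$-th sphere, according to the sign of $a_i$. Finitely many such maps suffice for all $z$. We obtain a bounded $\xi\in\Omega^k(\sigma)\otimes\g_{k-1}$ of integral $-z$ and a bounded $g\in G(\sigma)$ with $g*_0\xi$ horizontal. Outside $\sigma'$ we have $\xi=0$ and $g=1$.

Choose a bounded $v$ with $dv=-\xi$, and put $b=ge^v$. Then $b*_00=g*_0\xi$ by \eqref{eq:top}. On $\partial\sigma$ we have $\log b=v$, whose integral is $z$ by Stokes' theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
Put $\psi=u*_00$, $R=\ve^{-1/n}$ and $S=S_{1,R}$.

\smallskip
\noindent\textsc{Step I:} \emph{Extending the connection.}
We have $\|\psi_1\|\le C$, and $\|\psi_\ell\|\le A\ve\le AR^{1-\ell}$ for $2\le\ell\le n$. So $S\psi$ has dilatation at most $CR$. It is gauge equivalent to $0$, which is the pull-back of $\mu$ by a constant map.

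Apply Corollary~\ref{cor:shadow} to the model $(0,\mu)$ of $W$. It gives a null-homotopic $CR$-Lipschitz map $f\colon\partial\sigma\to W$, and a $0$-connection of dilatation at most $CR$ on $\partial\sigma\times[0,1]$ that joins $S\psi$ to $f^*\mu$. By Theorem~\ref{thm:BM}, $f$ has a $CR$-Lipschitz null-homotopy. Pulling $\mu$ back by it joins $f^*\mu$ to $0$ over $\partial\sigma\times[1,2]$.

Identify $\partial\sigma\times[0,2]$ with the shell between $\partial\sigma$ and $\partial\sigma'$, extend by zero over $\sigma'$, and apply $S^{-1}$. The result is a $0$-connection $\chi$ on $\sigma$ with
\begin{equation}\label{eq:chi}
\chi|_{\partial\sigma}=\psi,\qquad\chi|_{\sigma'}=0,\qquad\|\chi_\ell\|\le CR^{1-\ell}.
\end{equation}

\smallskip
\noindent\textsc{Step II:} \emph{Extending the gauge.}
By Lemma~\ref{lem:simplex}, $\chi=h*_00$ with $\|h\|\le C$ and $h=1$ on $\sigma'$. On $\partial\sigma$ write $h^{-1}u=e^v$. Then $e^v*_00=0$, so $v$ is closed. Let $z\in\g_{k-1}$ be the integral of its top-degree part. Since $|z|\le C$, Lemma~\ref{lem:bubble} provides a bounded element $b$. Put $v_b=\log b|_{\partial\sigma}$.

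The element $v_b$ is central, because it has top form degree on $\partial\sigma$ and the Lie algebra of $G(\partial\sigma)$ consists of forms of positive degree. Hence
\[
(hb)^{-1}u=e^{v-v_b}\quad\text{on }\partial\sigma .
\]
The coefficients of $v-v_b$ are closed forms of positive degree on a $(k-1)$-sphere, and those of top degree have integral zero. So $v-v_b=dy$ with $\|y\|\le C$. Extend $y$ to a form $\tilde y$ on $\sigma$ with $\|d\tilde y\|\le C$, and define
\[
\tilde u=h\,b\,e^{d\tilde y}.
\]
This is a bounded extension of $u$. We have $e^{d\tilde y}*_00=0$, and $b*_00$ is supported where $h=1$. Therefore
\[
\tilde u*_00=h*_0(b*_00)=\chi+b*_00 .
\]
The last term is horizontal, so \eqref{eq:chi} gives $\|(\tilde u*_00)^+\|\le C/R=C\ve^{1/n}$.
\end{proof}

\subsection{Small differentials}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Put $\ve_k=t^{\,n^{-k}}$, so that $t\le\ve_k\le1$. We construct an element $g$ of the gauge group over the successive skeleta of $K$. On the $k$-skeleton it will satisfy
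\begin{equation}\label{eq:skel}
\|g\|\le A_k,\qquad\|(g*_\delta\psi)^+\|\le A_k\ve_k ,
\end{equation}
where $A_k$ depends only on $k$, $n$ and $V$. Connections have form degree at least $2$, so we may take $g=1$ on the $1$-skeleton.

Let $\sigma$ be a $k$-simplex with $k\ge2$, and suppose that $g$ is defined on $\partial\sigma$. By Lemma~\ref{lem:simplex}, $\psi|_\sigma=h*_\delta0$ with $\|h\|\le C$. Put $u=gh$ on $\partial\sigma$. Then $u$ is bounded and $u*_\delta0=g*_\delta\psi$. By Remark~\ref{rem:gauge}.i,
\[
\|(u*_00)^+\|\le A_{k-1}\ve_{k-1}+Ct\le C\ve_{k-1}.
\]
Proposition~\ref{prop:ext} gives a bounded extension $\tilde u$ with $\|(\tilde u*_00)^+\|\le C\ve_k$. Define $g=\tilde uh^{-1}$ on $\sigma$. This extends $g|_{\partial\sigma}$, and $g*_\delta\psi=\tilde u*_\delta0$ differs from $\tilde u*_00$ by at most $Ct$. So \eqref{eq:skel} holds on $\sigma$.

Different $k$-simplices are treated independently, so the constants do not depend on $K$. Take $\psi'=g*_\delta\psi$.
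\end{proof}

\subsection{Iteration over scales}

\begin{proof}[Proof of Theorem~\ref{thm:dil}]
Let $K_m$ be the subdivision of $K$ at scale $1/m$, rescaled to have unit edges. By Facts~\ref{facts}.e there is a constant $A\ge1$ with
\begin{equation}\label{eq:subdiv}
A^{-1}m^{-q}\|\eta\|_K\le\|\eta\|_{K_m}\le A\,m^{-q}\|\eta\|_K
\end{equation}
for all $m$ and all $q$-forms $\eta$. Say that a $\delta$-connection $\omega$ is \emph{$(B,m)$-bounded} if
\[
\|\omega_{j,\ell}\|_K\le B^\ell L^{j+\ell}m^{1-\ell}\quad\text{for all }j,\ell .
\]
Set
\[
r=\bigl\lceil e^{\sqrt{\log L}}\bigr\rceil,\qquad t=r^{-n/c},\qquad B_0=(1+|\delta|)/t,\qquad C_2=A^2C_1 .
\]

\smallskip
\noindent\textbf{Claim.} \emph{If $B\ge B_0$ and $1\le m\le L$ is an integer, then every $(B,m)$-bounded connection is gauge equivalent to a $(C_2B,rm)$-bounded one.}
\smallskip

Put $\Lambda=L/m\ge1$ and $S=S_{AB,\Lambda}$. By \eqref{eq:subdiv} we have $\|\omega_{j,\ell}\|_{K_m}\le AB^\ell\Lambda^{j+\ell}$. So $\psi=S^{-1}\omega$ has norm at most $1$ on $K_m$. It is a connection for $\delta'=S^{-1}\delta S$. The block $\g_{j,\ell}\to\g_{j-1,\ell+p}$ of $\delta'$ is the corresponding block of $\delta$ multiplied by
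\[
(AB)^{-p}\Lambda^{1-p}.
\]
Only $p\ge1$ occurs, so this factor is at most $1/B$. Hence $|\delta'|\le t$.

Apply Proposition~\ref{prop:step} on $K_m$. Since $t^c=r^{-n}$, the resulting connection satisfies $\|\psi'_\ell\|_{K_m}\le C_1r^{1-\ell}$ for every $\ell$. The $\delta$-connection $\omega'=S\psi'$ is gauge equivalent to $\omega$, and
\[
\|\omega'_{j,\ell}\|_K\le A\,m^{j+1}(AB)^\ell\Lambda^{j+\ell}\,C_1r^{1-\ell}\le(C_2B)^\ell L^{j+\ell}(rm)^{1-\ell}.
\]
This proves the claim.

A connection of size at most $L$ is $(B_0,1)$-bounded. Let $J$ be the least integer with $r^J\ge L$, so that $J\le\sqrt{\log L}+1$. Applying the claim $J$ times gives a $(B,r^J)$-bounded connection $\omega$, where $B=C_2^JB_0$. Since $r^J\ge L$ and $\ell\le j$,
\[
\|\omega_{j,\ell}\|_K\le B^\ell L^{j+1}\le(BL)^{j+1}.
\]
So $\omega$ has dilatation at most $BL$. Finally,
\[
\log B=J\log C_2+\log(1+|\delta|)+\tfrac nc\log r\le C\sqrt{\log L}.\qedhere
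\]
\end{proof}

\section{Fibre integrals of regular maps}\label{sec:fibre}

The pull-back of $\omega_Z$ by a regular map of given degree can be arbitrarily large. We show that a change of gauge removes this difficulty.

\begin{theorem}\label{thm:size}
If $f\colon X\to Y$ is regular of degree at most $D$, where $D\ge1$, then $(\rho f)^*\omega_Z$ is gauge equivalent to a connection of size at most $CD$.
\end{theorem}

Let $\tau$ be the Nash retraction of a tubular neighbourhood of $X$ onto $X$ \cite[\S8.9]{BCR}. Inside this neighbourhood, fix a compact triangulated polyhedron $K$ whose interior contains $X$. We work with the smooth map $F=\rho f\tau\colon K\to Z$, which restricts to $\rho f$ on $X$.

\subsection{The B\'ezout estimate}

The next lemma combines the area formula with B\'ezout's theorem, a standard device in tame geometry \cite{YC}. We need the exact exponent.

\begin{lemma}\label{lem:bezout}
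Fix a compact convex polytope $T\subset\R^s$ of dimension $s$, a smooth form $\varphi$ on $T$, polynomial maps $e_1,\dots,e_p\colon T\to K$, and smooth forms $\eta_1,\dots,\eta_p$ on $Z$ whose degrees add up to $q$. There is a constant $C$ such that
\[
\Bigl|\int_T\varphi\wedge e_1^*F^*\eta_1\wedge\dots\wedge e_p^*F^*\eta_p\Bigr|\le CD^q
\]
for every regular map $f$ of degree at most $D$.
\end{lemma}

\begin{proof}
Expand all forms in Euclidean coordinates. Their coefficients are bounded, so it suffices to bound $\int_T|\det d\Phi|$ for maps $\Phi\colon T\to\R^s$ of the following kind: $s-q$ components of $\Phi$ are coordinates on $T$, and the other $q$ have the form $\rho_a f\tau e_i$, where $\rho_a$ is a coordinate of $\rho$. The image of $\Phi$ lies in a fixed box. By the area formula, it is enough to show that each fibre of $\Phi$ contains at most $CD^q$ regular points outside some null set $E\subset T$.

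The graph of $\rho_a$ is described by sign conditions on finitely many polynomials in $(y,z)\in\R^N\times\R$. For each $y\in Y$, one of them is a nonzero polynomial in $z$ that vanishes at $\rho_a(y)$, since otherwise the fibre of the graph would contain an interval. This polynomial or one of its $z$-derivatives has a simple root there. So $Y$ has a finite semi-algebraic partition such that, for each piece and each $a$, some polynomial $R$ satisfies
\begin{equation}\label{eq:R}
R(y,\rho_a(y))=0,\qquad\partial_zR(y,\rho_a(y))\ne0
\end{equation}
on that piece. Let $e$ bound the degrees of these polynomials.

Let $\Gamma$ be the graph of $x\mapsto(\tau e_1(x),\dots,\tau e_p(x))$, and let $\overline\Gamma$ be its complex Zariski closure. This variety has dimension $s$ and does not depend on $f$. There is a semi-algebraic set $E$ of dimension less than $s$ such that every $x\in T\setminus E$ has these properties:
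\begin{enumerate}[a.]
\item $x$ is interior to $T$, and the point of $\Gamma$ over $x$ is a smooth point of $\overline\Gamma$;
\item each $f\tau e_i$ maps a neighbourhood of $x$ into a single piece of the partition.
\end{enumerate}

Let $x\notin E$ be a regular point of $\Phi$ in a given fibre. Replace each equation $\rho_af\tau e_i=\gamma$ of this fibre by
\[
Q(x_i)^{e}\,R\bigl(P(x_i)/Q(x_i),\gamma\bigr)=0 .
\]
Here $f=P/Q$, the variable $x_i$ is the $i$-th block of coordinates on $\overline\Gamma$, and $R$ belongs to the piece given by (b). This is a polynomial equation of degree at most $eD$. Differentiating \eqref{eq:R} shows that its differential along $\Gamma$ at $x$ is a nonzero multiple of $d(\rho_af\tau e_i)$.

Thus $x$ gives a transverse, hence isolated, point of the intersection of $\overline\Gamma$ with $s-q$ hyperplanes and $q$ hypersurfaces of degree at most $eD$. By B\'ezout's inequality \cite[\S12.3]{Fu}, there are at most $\deg\overline\Gamma\cdot(eD)^q$ such points. The number of choices of the polynomials $R$ is bounded, and the lemma follows.
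\end{proof}

\subsection{Integral expressions}

We now need a class of forms that is closed under the operations used to change the gauge. The construction resembles the semi-algebraic forms of Kontsevich and Soibelman, developed in \cite{HLTV}.

\begin{definition}
Let $\sigma$ be a simplex of $K$. An \emph{expression of order $w$} on $\sigma$ is a rule that assigns to each $f$ a finite sum of fibre integrals
\[
\int_T\varphi\wedge e_1^*F^*\eta_1\wedge\dots\wedge e_p^*F^*\eta_p
\]
along projections $\sigma\times T\to\sigma$. Here $T$ is a product of simplices, $\varphi$ is a smooth form on $\sigma\times T$, the maps $e_i\colon\sigma\times T\to\sigma$ are polynomial, and the $\eta_i$ are smooth forms on $Z$ with $\sum\deg\eta_i\le w$. These data may not depend on $f$.

A rule that assigns to each $f$ an element of $\Omega^*(K)\otimes\g$ is \emph{admissible} if, for each $w$, its coefficients of weight $w$ are expressions of order $w$ on every simplex.
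\end{definition}

Let $\Pi$ and $H$ be Dupont's projection and homotopy, recalled in Section~\ref{subsec:dupont}.

\begin{lemma}\label{lem:adm}
Admissible rules are closed under linear combinations, brackets, $\delta_Z$, $\Pi$ and $H$. If $\beta$ is admissible, then the part of $\Pi\beta$ of weight $w$ has norm at most $CD^w$.
\end{lemma}

\begin{proof}
Up to sign, the product of fibre integrals over $T$ and $T'$ is a fibre integral over $T\times T'$, and the orders add. This handles brackets. The assertion for $\delta_Z$ holds because $\delta_Z$ does not lower weight.

Multiplication by a fixed smooth form changes only $\varphi$. A cone operator replaces $T$ by $[0,1]\times T$, and integration over a face $\sigma_0$ replaces $T$ by $\sigma_0\times T$. In both cases the $e_i$ are composed with fixed polynomial maps, and the order is unchanged. The operators $\Pi$ and $H$ are built from these three operations.

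The coefficients of $\Pi\beta$ with respect to the elementary forms are the integrals of $\beta$ over simplices. Lemma~\ref{lem:bezout} bounds them.
\end{proof}

\subsection{Choice of gauge}

Dupont's operators are used to fix a gauge in \cite{Ge}. We proceed one bracket length at a time.

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Write $\delta=\delta_Z$. We show by induction on $\ell$ that there is an admissible rule $\omega$ which gives, for each $f$, a connection gauge equivalent to $F^*\omega_Z$ and satisfying
\begin{equation}\label{eq:ind}
\|\omega_{j,\ell'}\|\le CD^{j+\ell'}\quad\text{for all }\ell'<\ell .
\end{equation}
For $\ell=1$, take $\omega=F^*\omega_Z$. It is admissible because its $(j,\ell')$-component has order $j+1\le j+\ell'$.

Given $\omega$, put $v=H\omega_\ell$. By \eqref{eq:MC} and Lemma~\ref{lem:adm}, $d\omega$ is admissible. So are $v$ and
\[
dv=\omega_\ell-\Pi\omega_\ell-H\,d\omega_\ell .
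\]
Hence $e^v*_\delta\omega$ is admissible by \eqref{eq:gauge}. It agrees with $\omega$ in lengths $<\ell$, and its component of length $\ell$ is
\[
\Pi\omega_\ell+H\,d\omega_\ell=\Pi\omega_\ell-H\bigl(\delta\omega+\tfrac12[\omega,\omega]\bigr)_\ell .
\]
In weight $w$, the first term is $O(D^w)$ by Lemma~\ref{lem:adm}. The second involves only components of $\omega$ of length $<\ell$. It is $O(D^w)$ by \eqref{eq:ind}, since $H$ is bounded in the supremum norm. This completes the induction.

Once $\ell>\dim K$, the connection has size at most $CD$. Now restrict it, together with the gauge transformation, to $X$.
\end{proof}

\section{The comparison theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X$ be a compact Nash manifold without boundary, and let $Y\subset\R^N$ be a simply connected Nash manifold. There is a constant $C$ such that:
\begin{enumerate}[a.]
\item if $\alpha\in[X,Y]$ contains a regular map of degree at most $D$, where $D\ge2$, then $\Lip\alpha\le D\exp(C\sqrt{\log D})$;
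\item if $Y$ is open in $\R^N$, then every $\alpha\in[X,Y]$ contains a polynomial map of degree at most $C\Lip\alpha$ whose values lie in a compact subset of $Y$ independent of $\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:size} and Corollary~\ref{cor:lip}. Constant factors are absorbed into the exponential because $D\ge2$.

Part (b) is classical. Choose $\ve>0$ so that the closed $\ve$-neighbourhood of the compact set $\iota(Z)$ lies in $Y$. Let $g\colon X\to Z$ be an $L$-Lipschitz map in $\rho_*\alpha$. Extend $\iota g$ to a $CL$-Lipschitz map from a cube containing $X$ to $\R^N$. By Jackson's theorem in several variables \cite{NS}, this extension is within $CL/D$ of a polynomial map of degree at most $D$. When $CL/D\le\ve$, the linear homotopy between the two maps on $X$ stays in the chosen neighbourhood.
\end{proof}

\begin{corollary}\label{cor:growth}
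The number of classes in $[X,Y]$ that contain a regular map of degree at most $D$ is bounded by a polynomial in $D$.
\end{corollary}

\begin{proof}
Manin and Weinberger \cite{MW} prove that the number of homotopy classes of $L$-Lipschitz maps from a finite complex to a simply connected one is bounded by a polynomial in $L$. Apply Theorem~\ref{thm:main}.a.
\end{proof}

Taking $Y=\R^N\setminus0$ gives a statement about polynomial systems.

\begin{corollary}
Let $N\ge3$ and $D\ge2$. Every polynomial map $X\to\R^N\setminus0$ of degree at most $D$ is homotopic to a polynomial map $P$ of degree at most $D\exp(C\sqrt{\log D})$ with $C^{-1}\le|P|\le C$ on $X$.
\end{corollary}

\section{Examples and further questions}\label{sec:ex}

\subsection{Homotopy groups}

Let $X=S^k$ with $k\ge2$. Identify $\pi_k(Y)\otimes\R$ with $H_{k-1}(\g,\delta_Z)$. Let $\mathcal F^\ell$ be the subspace of classes of cycles all of whose components have length at least $\ell$. Then $\mathcal F^1$ is the whole space, $\mathcal F^2$ is the kernel of the real Hurewicz map, and $\mathcal F^k=0$. The \emph{depth} of an element of infinite order is the largest $\ell$ such that its image lies in $\mathcal F^\ell$. Put
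\[
\nu=\sum_\ell(k+\ell-1)\dim\mathcal F^\ell/\mathcal F^{\ell+1}.
\]

\begin{theorem}\label{thm:pi}
Let $\alpha\in\pi_k(Y)$ have infinite order and depth $\ell$, and put $w=k+\ell-1$.
\begin{enumerate}[a.]
\item There is a constant $C_\alpha$ such that, for all integers $N\ge2$,
\[
C_\alpha^{-1}N^{1/w}\le\Lip(N\alpha)\le N^{1/w}\exp\bigl(C_\alpha\sqrt{\log N}\,\bigr).
\]
\item For large $L$, the number of $\beta\in\pi_k(Y)$ with $\Lip\beta\le L$ lies between $L^\nu\exp(-C\sqrt{\log L})$ and $CL^\nu$.
\end{enumerate}
If $Y$ is open, both statements hold with $\deg$ in place of $\Lip$. For any $Y$, the lower bound in {\rm(a)} and the upper bound in {\rm(b)} hold for $\deg$.
\end{theorem}

\begin{proof}
Choose a basis $(a_i)$ of $\pi_k(Y)\otimes\R$ adapted to the filtration, and let $\ell_i$ be the depth of $a_i$. If $\beta\in\pi_k(Y)$ has image $\sum\beta_ia_i$, put
\[
|\beta|=\max\bigl(2,\ \max_i|\beta_i|^{1/(k+\ell_i-1)}\bigr).
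\]
We claim that
\begin{equation}\label{eq:box}
|\beta|\le C\Lip\beta,\qquad|\beta|\le C\deg\beta,\qquad\Lip\beta\le|\beta|\exp\bigl(C\sqrt{\log|\beta|}\,\bigr).
\end{equation}

An $L$-Lipschitz representative of $\beta$ induces a connection of size $O(L)$. By Theorem~\ref{thm:size}, so does a regular representative of degree $L$, after a change of gauge. By Lemma~\ref{lem:sphere} and Theorem~\ref{thm:model}, the image of $\beta$ is then the class of a cycle $z$ with $|z_m|\le CL^{k+m-1}$ for all $m$. The class of a cycle modulo $\mathcal F^{m+1}$ is a linear function of its components of length at most $m$. So $|\beta_i|\le CL^{k+\ell_i-1}$, which gives the first two inequalities.

For the third, represent each $a_i$ by a fixed cycle $z^i$ with components of length at least $\ell_i$. The connection $\vol\otimes\sum\beta_iz^i$ has size $O(|\beta|)$. By Lemma~\ref{lem:sphere} and Theorem~\ref{thm:model}, it is gauge equivalent to the connection induced by any Lipschitz representative of $\beta$. Now apply Corollary~\ref{cor:lip}.

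Since $|N\alpha|\asymp N^{1/w}$, part (a) follows from \eqref{eq:box}. The group $\pi_k(Y)$ is finitely generated, so it maps with finite kernel onto a lattice. The condition $|\beta|\le L$ defines a box of volume $\asymp L^\nu$, all of whose sides tend to infinity with $L$. It therefore holds for $\asymp L^\nu$ elements, and (b) follows. The assertions about $\deg$ follow from \eqref{eq:box} and Theorem~\ref{thm:main}.b.
\end{proof}

Every finite simply connected complex is homotopy equivalent to an open semi-algebraic set, so the statements about $\Lip$ apply to all such complexes. In particular, if $\alpha\in\pi_k$ has zero rational Hurewicz image, then $N\alpha$ has a representative with Lipschitz constant at most $N^{1/(k+1)+o(1)}$. This is the exponent predicted by Gromov \cite{Gr99}; see \cite[\S1.1]{BM}.

\begin{example}
Let $Y=\R^{2m+1}\setminus0$ and $k=4m-1$. Then $\g$ is free on one generator $x$, and $\pi_k(Y)\otimes\R$ is spanned by $[x,x]$, which has depth $2$. So a regular map $S^{4m-1}\to Y$ of degree $D$ has Hopf invariant $O(D^{4m})$. This order is attained. Indeed, compose a map of nonzero Hopf invariant with an $O(L)$-Lipschitz self-map of $S^{2m}$ of degree $L^{2m}$, as in \cite{Gr78}, and apply Theorem~\ref{thm:main}.b.
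\end{example}

\begin{example}
Let $Y$ be the complement of a finite set of at least two points in $\R^3$. All generators of $\g$ have degree $1$, so every element of infinite order in $\pi_k(Y)$ has depth $k-1$. If $b$ is the rank of $\pi_k(Y)$, then regular maps $S^k\to Y$ of degree at most $D$ represent $D^{(2k-2)b+o(1)}$ classes.
\end{example}

\subsection{Limits of the results}

The subpolynomial factor cannot be replaced by a constant in Corollary~\ref{cor:lip}, nor in the bound for $\Lip$ in Theorem~\ref{thm:pi}.a. Indeed, \cite[Thm.~C]{BM} gives an element $\alpha$ of a group $\pi_5$ with zero Hurewicz image and $\Lip(N\alpha)/N^{1/6}\to\infty$. We do not know whether the factor is needed in Theorem~\ref{thm:main}.a.

Some hypothesis on the fundamental group is necessary in Corollary~\ref{cor:growth}. The proof of Theorem~\ref{thm:main}.b does not use simple connectivity, so loops of degree at most $D$ in the twice punctured plane represent exponentially many classes. We do not know whether Theorem~\ref{thm:main}.a holds for arbitrary fundamental groups.

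\appendix

\section{Background on forms and quantitative homotopy}\label{sec:app}

\subsection{Flat forms}

A \emph{flat form} on a simplex is a bounded measurable form whose distributional differential is bounded. Flat forms have well-defined restrictions to faces, and a flat form on a complex is a compatible family of flat forms on its simplices. We use the following standard properties; see \cite[Chs.~IX, X]{Wh}, \cite[\S2]{BM} and \cite[\S2]{Ma}.

\begin{facts}\label{facts}\mbox{}
\begin{enumerate}[a.]
\item $\Omega^*(K)$ is a commutative differential graded algebra. It contains the piecewise smooth forms and computes $H^*(K;\R)$.
\item An $L$-Lipschitz map $f$ induces a morphism of these algebras, and $\|f^*\eta\|\le L^q\|\eta\|$ for $q$-forms $\eta$.
\item An exact form $\eta$ on $K$ has a primitive of norm at most $C(K)\|\eta\|$. On a simplex one may use the \emph{cone operator} at a point, which integrates along the segments from that point.
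\item A form $\eta$ on $\partial\sigma$ has an extension $\tilde\eta$ to $\sigma$ with $\|\tilde\eta\|+\|d\tilde\eta\|\le C(\|\eta\|+\|d\eta\|)$, given by radial projection and a cut-off function.
\item For each integer $m\ge1$, the complex $K$ has a subdivision whose simplices are affinely bi-Lipschitz to regular simplices of edge $1/m$, with a constant depending only on $\dim K$ \cite{EG}.
\end{enumerate}
\end{facts}

\subsection{Dupont's operators}\label{subsec:dupont}

Order the vertices of $K$. On piecewise smooth forms there are operators $\Pi$ and $H$, of degrees $0$ and $-1$, which commute with restriction to simplices and satisfy
\[
dH+Hd=1-\Pi ;
\]
see \cite{Du} and \cite[\S3]{Ge}. On each simplex,
\[
\Pi\eta=\sum_{\sigma_0}\Bigl(\int_{\sigma_0}\eta\Bigr)\lambda_{\sigma_0},
\]
where $\sigma_0$ runs over the faces and $\lambda_{\sigma_0}$ is Whitney's elementary form. The operator $H$ is a finite sum of terms
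\[
\eta\mapsto\pm\lambda_{\sigma_0}\wedge\kappa_{i_p}\cdots\kappa_{i_0}\eta ,
\]
where $i_0,\dots,i_p$ are the vertices of $\sigma_0$ and $\kappa_i$ is the cone operator at the vertex $i$. In particular, both operators are bounded in the supremum norm.

\subsection{Shadowing and null-homotopies}

Let $Z$ be a compact simply connected Riemannian manifold, possibly with boundary. Fix a real Sullivan minimal model $m_Z\colon\mathcal M\to\Omega^*(Z)$ and norms on its spaces of generators. A morphism $\phi\colon\mathcal M\to\Omega^*(K)$ has dilatation at most $L$ if $\|\phi(v)\|\le L^q|v|$ for generators $v$ of degree $q$.

\begin{theorem}[Manin {\cite[Thm.~4-1]{Ma}}; see {\cite[\S6]{BM}} for flat forms]\label{thm:shadow}
For each complex $K$ there is a constant $C$ with the following property. Let $f\colon K\to Z$ be Lipschitz, and let $\phi$ be a morphism of dilatation at most $L$, where $L\ge1$, that is algebraically homotopic to $f^*m_Z$. Then $f$ is homotopic to a $CL$-Lipschitz map $g$. Moreover, $\phi$ and $g^*m_Z$ are the two ends of a morphism $\mathcal M\to\Omega^*(K\times[0,1])$ of dilatation at most $CL$.
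\end{theorem}

\begin{corollary}\label{cor:shadow}
Let $(\delta,\omega_Z)$ be a model of $Z$. Suppose that $f^*\omega_Z$ is gauge equivalent to a connection $\omega$ of dilatation at most $L$, where $L\ge1$. Then $f$ is homotopic to a $CL$-Lipschitz map $g$. If $\delta=0$, then $\omega$ and $g^*\omega_Z$ are the two ends of a connection on $K\times[0,1]$ of dilatation at most $CL$.
\end{corollary}

\begin{proof}
Choose a minimal model $\mathcal M\to C^*(\g,\delta)$, and let $m_Z$ be its composite with the morphism defined by $\omega_Z$. Each generator of $\mathcal M$ maps to a fixed polynomial of the same total degree. So $\omega$ induces a morphism $\phi$ of dilatation at most $CL$.

Write $\omega=e^v*_\delta f^*\omega_Z$. The connection $e^{sv}*_\delta f^*\omega_Z$, with coefficients in $\Omega^*(K)\otimes\R[s,ds]$, gives an algebraic homotopy from $f^*m_Z$ to $\phi$. Thus Theorem~\ref{thm:shadow} applies. If $\delta=0$, the algebra $C^*(\g,0)$ is itself minimal, and morphisms out of it are connections.
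\end{proof}

Spheres are scalable, and scalability is preserved by wedge sums and by homotopy equivalence. So the following is a case of \cite[Thms.~A and B]{BM}.

\begin{theorem}[Berdnikov--Manin]\label{thm:BM}
Let $W$ be a complex homotopy equivalent to a wedge of simply connected spheres. For each complex $K$ there is a constant $C$ such that every null-homotopic $L$-Lipschitz map $K\to W$ has a $C(L+1)$-Lipschitz null-homotopy $K\times[0,1]\to W$.
\end{theorem}

\end{document}
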